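\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Tb}{\mathbb T}
\newcommand{\Nb}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\hg}{\widehat\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\detp}{\mathrm{det}^{+}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\mvol}{mvol}
\DeclareMathOperator{\vrk}{vrk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
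\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Sofic Mean Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finitely presented algebraic action of a sofic group, we prove a two-term asymptotic formula for the volume of a thin tube around the space of approximately equivariant maps. The first term is given by the von Neumann-L\"uck rank. The second, which we call the mean volume, is the logarithm of a Fuglede-Kadison determinant minus a height. When the rank is zero the mean volume is the entropy, so we obtain an entropy formula for all finitely presented modules. For amenable groups the mean volume equals the $L^2$-torsion, which extends the Li-Thom theorem to nonzero Euler characteristic.

We also extend to sofic groups Peters' duality between algebraic and topological entropy, for all countable modules, and Yuzvinskii's addition formula, for all compact group extensions.
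\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countable group. A countable left $\Zb\Gamma$-module $\cM$ determines an action of $\Gamma$ by automorphisms on the compact group $\widehat\cM$. Two dynamical invariants of these \emph{algebraic actions} have been matched with $L^2$-invariants of $\cM$.

The first is the mean dimension. For sofic $\Gamma$, Li and Liang \cite{LL} proved that it equals the von Neumann-L\"uck rank $\vrk(\cM)$, completing work of Hayes \cite{Hayes17}.

The second is the entropy. For $f\in M_{m,n}(\Zb\Gamma)$ put
$$\cM_f=(\Zb\Gamma)^{1\times n}/(\Zb\Gamma)^{1\times m}f,$$
and let $\detp f$ be the Fuglede-Kadison determinant of $f$ on the orthogonal complement of its kernel. After work of Lind-Schmidt-Ward \cite{LSW}, Deninger \cite{Deninger} and Li \cite{Li12}, it was shown by Li and Thom \cite{LT} that, for amenable $\Gamma$, the entropy equals the $L^2$-torsion whenever $\cM$ has a finite free resolution of Euler characteristic zero. For the sofic entropy of \cite{Bowen10, KL11}, Hayes \cite{Hayes16} proved that if $\vrk(\cM_f)=0$ then the entropy of $\widehat{\cM_f}$ is at most $\log\detp f$, with equality when $f$ is square.

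These results leave three gaps. For a matrix which is not square there is only an inequality. When $\vrk(\cM)>0$ the entropy is infinite and does not see the determinant, even for amenable groups. Finally, the two general tools of the amenable theory, Peters' duality and Yuzvinskii's addition formula, have had only partial sofic versions. Li and Liang drew attention to the parallel between the two correspondences and proposed addition formulas for sofic entropy as a further problem \cite[Section 1]{LL}. We address all three gaps. Our main point is that the rank and the determinant are the first two terms of a single expansion.

Fix a sofic approximation sequence $\Sigma$ for $\Gamma$ and a free ultrafilter $\omega$. Let $A=(a_1,\dots,a_n)$ generate $\cM$. For a sofic approximation $\sigma:\Gamma\to\Sym(d)$, evaluation on $A$ sends the approximately equivariant maps $[d]\to\widehat\cM$ into the torus $\Tb^{nd}$. Let $v_\eps(\cM,A)$ be the exponential growth rate in $d$ of the volume of the $\eps\sqrt d$-neighborhood of the image (Definition~\ref{D-tube}). For a Euclidean ball of dimension $kd$ and radius $\eps\sqrt d$ the corresponding rate is
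$$\Omega(k,\eps)=\frac k2\log\frac{2\pi e\,\eps^2}{k},\qquad \Omega(0,\eps)=0.$$
We also attach to $f$ a \emph{height} $\hgt(f)$, which measures the sparseness of the lattices of integer relations among the rows of the finite models of $f$ (Definition~\ref{D-height}).

\begin{theorem}\label{T-tube}
Let $\Gamma$ be a countable sofic group, let $f\in M_{m,n}(\Zb\Gamma)$, and let $A$ be the standard generating tuple of $\cM=\cM_f$. Then $0\le\hgt(f)\le\log\detp f$, and as $\eps\to0$,
$$v_\eps(\cM,A)=\Omega\big(n-\vrk(\cM),\eps\big)+\log\detp f-\hgt(f)+o(1).$$
\end{theorem}

Thus the constant term $\log\detp f-\hgt(f)$ depends on the presentation only through $(\cM,A)$. We call it the \emph{mean volume} and denote it by $\mvol(\cM,A)$. It is related to the metric mean dimension as the logarithm of Minkowski content is related to Minkowski dimension.

Let $h^\eps(\vartheta^A|\widehat\cM)$ be the sofic entropy at scale $\eps$ for the pseudometric defined by $A$ (Section~\ref{S-prelim}). The following corollary sharpens the formula for the metric mean dimension of a finitely presented module to one with a bounded error. It also identifies the defect in Hayes' inequality.

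\begin{corollary}\label{C-entropy}
In the setting of Theorem~\ref{T-tube},
$$h^\eps(\vartheta^A|\widehat\cM)=\vrk(\cM)\,|\log\eps|+O(1)\qquad(\eps\to0).$$
If $\vrk(\cM)=0$, then the sofic topological entropy is
$$h(\widehat\cM)=\mvol(\cM,A)=\log\detp f-\hgt(f).$$
\end{corollary}

We compute the height in two cases. Consider an exact sequence
\begin{equation}\label{E-resolution}
0\to(\Zb\Gamma)^{1\times n_N}\xrightarrow{\ \cdot f_N\ }\cdots\xrightarrow{\ \cdot f_2\ }(\Zb\Gamma)^{1\times n_1}\xrightarrow{\ \cdot f_1\ }(\Zb\Gamma)^{1\times n_0}\to\cM\to0.
\end{equation}
Its $L^2$-torsion is $\sum_{j=1}^N(-1)^{j+1}\log\detp f_j$.

\begin{theorem}\label{T-torsion}
Let $A$ denote the standard generating tuple.
\begin{enumerate}
\item If $\Gamma$ is sofic and $f\in M_{m,n}(\Zb\Gamma)$ satisfies $\vrk(\cM_f)=n-m$, then $\mvol(\cM_f,A)=\log\detp f$.
\item If $\Gamma$ is amenable, then for every resolution \eqref{E-resolution}, of any Euler characteristic, $\mvol(\cM,A)$ equals its $L^2$-torsion.
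\end{enumerate}
In particular, in both cases the mean volume is independent of $\Sigma$ and $\omega$.
\end{theorem}

In rank zero, these statements are the equalities for topological entropy of Hayes and of Li-Thom quoted above. Our proof uses neither of them.

Our next result concerns arbitrary countable modules. Peters \cite{Peters} expressed the entropy of an algebraic $\Zb$-action through the growth of sumsets in $\cM$, and this holds for all amenable groups \cite{LT}. For sofic groups, Liang \cite{Liang} obtained an analogue for finitely generated modules which are torsion as abelian groups. The sofic mean length of \cite{LL} is defined by dividing $\cM^d$ by the subgroup generated by the relations $\delta_vb-\delta_{sv}sb$. We allow only combinations of these relations with \emph{bounded coefficients}, and obtain an algebraic entropy $h^{\rm alg}(\cM_1|\cM_2)$ (Definition~\ref{D-alg}). We compare it with the entropy $h(Y|X)$ of a factor $Y$ relative to an extension $X$, introduced in \cite{LL}.

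\begin{theorem}\label{T-Peters}
For every countable sofic group $\Gamma$ and all countable $\Zb\Gamma$-modules $\cM_1\subseteq\cM_2$,
$$h^{\rm alg}(\cM_1|\cM_2)=h(\widehat{\cM_1}|\widehat{\cM_2}).$$
\end{theorem}

The addition formula for entropy goes back to Yuzvinskii \cite{Yuz} and R.~Bowen \cite{RBowen} for $\Zb$, and to Li \cite{Li12} for amenable groups. Bowen and Gutman \cite{BG} proved versions for the $f$-invariant. For sofic entropy the classical formula is false, by the Ornstein-Weiss example \cite{OW}; see also \cite{GS}. It becomes true when the entropy of the base is taken relative to the total space.

\begin{theorem}\label{T-addition}
Let a countable sofic group $\Gamma$ act on a compact metrizable group $G$ by continuous automorphisms, and continuously on a compact metrizable space $X$ with $h(X)\ne-\infty$. Suppose that $G$ acts freely and continuously on $X$ from the right, with $s(xg)=(sx)(sg)$. Then for every closed $\Gamma$-invariant subgroup $K$ of $G$,
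$$h(X/K|X)=h(X/G|X)+h(G/K|G).$$
In particular $h(X)=h(X/G|X)+h(G)$.
\end{theorem}

Two limitations should be stated. Outside the cases of Theorem~\ref{T-torsion} we do not evaluate the height, and we do not claim that it is independent of $\Sigma$ and $\omega$. Also, part (2) of that theorem cannot hold for all sofic groups. Over the fundamental group of a closed hyperbolic $3$-manifold, the trivial module $\Zb$ has zero rank and zero entropy but nonzero $L^2$-torsion \cite{Luck}.

The proofs of Theorems~\ref{T-tube}, \ref{T-torsion} and \ref{T-Peters} replace counting by Gaussian sums, to which Poisson summation applies. The lattice estimates are of the kind introduced by Banaszczyk \cite{Ban}, and the use of theta series as a substitute for counting lattice points comes from Arakelov geometry \cite{vdGS, Bost}. The identity ``entropy $=$ determinant $-$ height'' is modeled on the relation between torsion, determinants and regulators of integer matrices \cite{BV}. The Gaussian cutoff removes any need to control their small singular values.

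Section~\ref{S-prelim} collects definitions and Gaussian estimates. Theorem~\ref{T-tube} and Corollary~\ref{C-entropy} are proved in Section~\ref{S-volume}, and Theorem~\ref{T-torsion} in Section~\ref{S-torsion}. Section~\ref{S-alg} introduces the algebraic entropy and proves Theorem~\ref{T-Peters}. Section~\ref{S-addition} proves Theorem~\ref{T-addition}.

All modules are left modules. We write $[d]=\{1,\dots,d\}$ and $\Tb=\Rb/\Zb$. The symbol $|\cdot|$ denotes the Euclidean norm on $\Rb^p$ and the Euclidean distance to $0$ on $\Tb^p$. For an element $y$ of an abelian group $H$ and $v\in[d]$, the element $\delta_vy\in H^d$ has value $y$ at $v$ and $0$ elsewhere.

\section{Preliminaries}\label{S-prelim}

\subsection{Sofic entropy}

From now on $\Gamma$ is a countable sofic group and $\Sigma=\{\sigma_\nu:\Gamma\to\Sym(d_\nu)\}_{\nu\in\Nb}$ is a sofic approximation sequence. This means that $d_\nu\to\infty$ and that, for all $s,s'\in\Gamma$, the proportion of $v$ with $\sigma_{\nu,s}\sigma_{\nu,s'}v=\sigma_{\nu,ss'}v$ tends to $1$, as does the proportion with $\sigma_{\nu,s}v\ne\sigma_{\nu,s'}v$ when $s\ne s'$. We fix a free ultrafilter $\omega$ on $\Nb$ and suppress $\Sigma,\omega$ from the notation.

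We write $\sigma$ and $d$ for $\sigma_\nu$ and $d_\nu$, and $sv$ for $\sigma_sv$. ``For good $\sigma$'' means for all large $\nu$. The \emph{growth rate} of a nonnegative quantity $Q(\sigma)$ is
$$\gr Q=\lim_{\nu\to\omega}\frac1{d_\nu}\log Q(\sigma_\nu).$$

\begin{lemma}\label{L-mean}
Let $u,w$ be nonnegative continuous functions on a compact space $Z$, with $w=0$ wherever $u=0$. For every $\eps>0$ there is $\delta>0$ such that, for all $d$ and $z\in Z^d$,
$$\frac1d\sum_vu(z_v)^2\le\delta^2\quad\text{implies}\quad\frac1d\sum_vw(z_v)^2\le\eps^2.$$
\end{lemma}
\begin{proof}
The function $u$ is bounded away from zero on $\{w\ge\eps/2\}$. Hence $w\le\eps/2+Cu$ for some $C>0$, and we take $\delta=\eps/(2C)$.
\end{proof}

Let $\Gamma$ act continuously on a compact space $X$ with compatible metric $\rho$. For a continuous pseudometric $\rho'$ on $X$ and $\varphi,\psi\in X^d$, put $\rho'_2(\varphi,\psi)=(\frac1d\sum_v\rho'(\varphi_v,\psi_v)^2)^{1/2}$. For finite $F\subseteq\Gamma$ and $\delta>0$ let
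$$\Map(\rho,F,\delta,\sigma)=\{\varphi\in X^d:\rho_2(s\varphi,\varphi\circ\sigma_s)\le\delta\text{ for all }s\in F\}.$$
Let $N_\eps(\cdot,\rho'_2)$ be the largest size of a subset whose points are at mutual distance greater than $\eps$, and set
$$h^\eps(\rho'|X)=\inf_{F,\delta}\gr N_\eps(\Map(\rho,F,\delta,\sigma),\rho'_2).$$
If $Y$ is a factor of $X$ and $\rho'$ is the pullback of a compatible metric on $Y$, then
$$h(Y|X)=\sup_{\eps>0}h^\eps(\rho'|X)$$
is the relative entropy of \cite[Definition 9.3]{LL}. By Lemma~\ref{L-mean} it does not depend on the metrics. The sofic topological entropy is $h(X)=h(X|X)$. It also equals $\sup_\eps h^\eps(\rho'|X)$ for any $\rho'$ whose $\Gamma$-translates separate points \cite[Proposition 2.4]{KL13b}.

For a module $\cM$ the action on $\widehat\cM$ is $(sx)(a)=x(s^{-1}a)$. A finite family $A$ in $\cM$ defines the pseudometric
$$\vartheta^A(x,y)=\Big(\sum_{a\in A}|x(a)-y(a)|^2\Big)^{1/2}.$$
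Its translates separate points when $A$ generates $\cM$.

\subsection{Ranks and determinants}

Write $f\in M_{m,n}(\Zb\Gamma)$ as $\sum_sf_ss$ with $f_s\in M_{m,n}(\Zb)$, and let $\|f\|_1$ be the sum of the absolute values of all coefficients. View $f$ as an operator $\ell^2(\Gamma)^n\to\ell^2(\Gamma)^m$. Let $\mu_f$ be the spectral measure of $ff^*$ for the von Neumann trace, of total mass $m$. Then
$$\rk f=\mu_f((0,\infty)),\qquad\log\detp f=\frac12\int_{(0,\infty)}\log\lambda\,d\mu_f(\lambda),$$
and $\vrk(\cM_f)=n-\rk f$ \cite[Section 7]{LL}.

Define an integer $md\times nd$ matrix $\sigma_f$ by
$$(\sigma_fx)_v=\sum_sf_s\,x_{\sigma_s^{-1}v}\qquad(x\in(\Rb^n)^d).$$
It also maps $\Tb^{nd}$ to $\Tb^{md}$. On row vectors it acts by
\begin{equation}\label{E-row}
(\delta_vy)\sigma_f=\sum_s\delta_{\sigma_s^{-1}v}\,yf_s\qquad(y\in\Zb^{1\times m}).
\end{equation}
Its operator norm is at most $\|f\|_1$. The eigenvalue counting measures of $\sigma_f\sigma_f^{T}$, divided by $d$, converge weakly to $\mu_f$, because their moments converge. We shall use the sofic L\"uck approximation theorem \cite{ES, Thom}:
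\begin{equation}\label{E-Luck}
\frac1d\rank\sigma_f\to\rk f\qquad(\nu\to\infty).
\end{equation}

\subsection{Gaussian sums}

For $t>0$ put $\gamma_t(z)=e^{-\pi|z|^2/t^2}$ on $\Rb^p$, and $\gamma_t(S)=\sum_{z\in S}\gamma_t(z)$. Let $\theta(t)=\gamma_t(\Zb)$ and $\theta(0)=1$. The function $\theta$ is continuous and increasing, and $\theta(t)=t\theta(1/t)$. In particular $\theta(t)/t\to1$ as $t\to\infty$.

For a positive definite quadratic form $Q$, the inequality $\cosh\ge1$ gives
\begin{equation}\label{E-cosh}
e^{-Q(w+z)}+e^{-Q(w-z)}\ge2e^{-Q(z)}e^{-Q(w)}.
\end{equation}

\begin{lemma}[cf.\ \cite{Ban}]\label{L-Gauss}
Let $\Lambda$ be a subgroup of $\Zb^q$, $z\in\Rb^q$ and $r,a>0$.
\begin{enumerate}
\item $\gamma_r(z)\gamma_r(\Lambda)\le\gamma_r(z+\Lambda)\le\gamma_r(\Lambda)$.
\item $r^{-\rank\Lambda}\gamma_r(\Lambda)$ is nonincreasing in $r$, with limit $1/\covol(\Lambda)$.
\item $\gamma_r(\{w\in z+\Lambda:|w|\ge a\})\le2^qe^{-2a^2/r^2}\gamma_r(\Lambda)$. The factor $2^qe^{-2a^2/r^2}$ is less than $1/2$ if $a\ge r\sqrt q$.
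\item $\gamma_r(\Lambda)\le\theta(r)^{\rank\Lambda}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first inequality of (1) is \eqref{E-cosh} summed over $w\in\Lambda$. Write $z=z_0+z_1$ with $z_0$ in the span of $\Lambda$ and $z_1$ orthogonal to it. Poisson summation in that span gives
$$\gamma_r(z+\Lambda)=\gamma_r(z_1)\frac{r^{\rank\Lambda}}{\covol(\Lambda)}\sum_{\xi\in\Lambda^*}\gamma_{1/r}(\xi)e^{2\pi i\langle\xi,z_0\rangle},$$
which yields the second inequality of (1), and (2). For $|w|\ge a$ we have $\gamma_r(w)\le e^{-2a^2/r^2}\gamma_{2r}(w)$, since $3\pi/4>2$. So (3) follows from (1) and (2). For (4), some coordinate projection onto $\Zb^{\rank\Lambda}$ is injective on $\Lambda$, and it does not increase norms.
\end{proof}

On $\Tb^p$ we use the even probability density
$$\hg_t(x)=\sum_{u\in\Zb^p}\gamma_t(u)e^{2\pi i\langle u,x\rangle}=t^p\sum_{z\in x+\Zb^p}e^{-\pi t^2|z|^2}.$$
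It satisfies $0<\hg_t\le\hg_t(0)=\theta(t)^p$. Comparing terms in the second expression gives
\begin{align}
\hg_t(x+y)+\hg_t(x-y)&\ge2e^{-\pi t^2|y|^2}\hg_t(x),\label{E-shift}\\
\hg_t(x)&\le2^pe^{-2t^2|x|^2}\hg_{t/2}(x).\label{E-tail}
\end{align}

\begin{lemma}\label{L-sparse}
Given $a,C,\eta>0$, there are $K\in\Nb$ and $\eta'>0$ such that the following hold for every $d$.
\begin{enumerate}
\item If $q\le Cd$, then at most $e^{\eta d}$ vectors $w\in\Zb^q$ with $|w|\le a\sqrt d$ have all their nonzero entries larger than $K$ in absolute value.
\item If $q\le\eta'd$, then at most $e^{\eta d}$ vectors $w\in\Zb^q$ satisfy $|w|\le a\sqrt d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\lambda=\eta/(2a^2)$. Both numbers are at most $e^{\eta d/2}(\sum_je^{-\lambda j^2})^q$, where $j$ runs over the permitted entries. In (1) the sum tends to $1$ as $K\to\infty$. In (2) it is a constant.
\end{proof}

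\section{Sofic mean volume}\label{S-volume}

This section contains the proofs of Theorem~\ref{T-tube} and Corollary~\ref{C-entropy}.

\begin{definition}\label{D-tube}
Let $A=(a_1,\dots,a_n)$ generate $\cM$, and let $\rho$ be a compatible metric on $\widehat\cM$. For $\varphi\in\widehat\cM^d$ put $A(\varphi)=(\varphi_v(a_j))_{v,j}\in\Tb^{nd}$. For $\eps>0$ define
$$v_\eps(\cM,A)=\inf_{F,\delta}\gr\vol\big\{x\in\Tb^{nd}:\dist\big(x,A(\Map(\rho,F,\delta,\sigma))\big)\le\eps\sqrt d\big\}.$$
By Lemma~\ref{L-mean} this does not depend on $\rho$.
\end{definition}

\begin{definition}\label{D-height}
For $f\in M_{m,n}(\Zb\Gamma)$ let $\Lambda_\sigma(f)=\{w\in\Zb^{md}:w\sigma_f=0\}$. The \emph{height} of $f$ is
$$\hgt(f)=\lim_{r\to\infty}\Big((m-\rk f)\log r-\gr\gamma_r(\Lambda_\sigma(f))\Big).$$
\end{definition}

By \eqref{E-Luck}, $\frac1d\rank\Lambda_\sigma(f)\to m-\rk f$. Thus Lemma~\ref{L-Gauss}(2) shows that the expression under the limit is nondecreasing in $r$. Lemma~\ref{L-Gauss}(4) shows that $\hgt(f)\in[0,\infty]$, and that
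\begin{equation}\label{E-full}
\hgt(f)=0\quad\text{if }\rk f=m.
\end{equation}
Letting $r\to\infty$ before $\nu\to\omega$, with $\rank\Lambda_\sigma(f)$ as the exponent, would give instead the growth rate of the covolume of $\Lambda_\sigma(f)$.

For the rest of the section fix $f$, $\cM=\cM_f$ and the standard generators $A$. Put $k=\rk f$ and
$$S_\delta=\{x\in\Tb^{nd}:|\sigma_fx|\le\delta\sqrt d\}.$$
We first pass from approximately equivariant maps to these approximate kernels, as is done for entropy in \cite{Hayes16}.

\begin{lemma}\label{L-kernel}
Let $v'_\eps=\inf_\delta\gr\vol\{x:\dist(x,S_\delta)\le\eps\sqrt d\}$. For all $\eps,\eta>0$,
$$v_\eps(\cM,A)\le v'_\eps\le v_{\eps+\eta}(\cM,A).$$
\end{lemma}
\begin{proof}
Let $\varphi\in\widehat\cM^d$. For each $v$ we have $\sum_sf_s(\varphi_v(sa_j))_j=0$. If $v=sv'$, then
$$\varphi_v(sa_j)-\varphi_{v'}(a_j)=(\varphi_{sv'}-s\varphi_{v'})(sa_j).$$
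So for given $\delta$, Lemma~\ref{L-mean} gives $A(\Map(\rho,F,\delta',\sigma))\subseteq S_\delta$ whenever $F$ contains the support of $f$ and $\delta'$ is small. This proves the first inequality.

For the second, fix $F$ and $\delta'$. It suffices to find $\delta$ such that, for good $\sigma$, every $x\in S_\delta$ is within $\eta\sqrt d$ of $A(\Map(\rho,F,\delta',\sigma))$. Let $\tilde X\supseteq\widehat\cM$ be the dual of the free module with basis $e_1,\dots,e_n$. We may assume that $\rho$ is the restriction of a compatible metric on $\tilde X$. Define $\psi\in\tilde X^d$ by
$$(\psi_v(s'e_j))_j=x_{\sigma_{s'}^{-1}v}\qquad(s'\in\Gamma).$$
For fixed $s,s'\in\Gamma$, the following hold for all $v$ outside a set of size $o(d)$ which does not depend on $x$:
\begin{itemize}
\item $(\psi_v(e_j))_j=x_v$;
\item $s\psi_v$ and $\psi_{sv}$ agree on each $s'e_j$;
\item the values of $\psi_v$ on the rows of $s'f$ are the entries of $(\sigma_fx)_{\sigma_{s'}^{-1}v}$.
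\end{itemize}

Let $\eta'>0$. By compactness there is a finite set $E\subseteq\Gamma$ with two properties. Points of $\tilde X$ which agree on all $s'e_j$ with $s'\in E$ are within $\eta'$ of each other. Points which vanish on the rows of all $s'f$ with $s'\in E$ are within $\eta'$ of $\widehat\cM$. The first property gives $\rho_2(s\psi,\psi\circ\sigma_s)\le2\eta'$ for $s\in F$ and good $\sigma$. By the second, we can apply Lemma~\ref{L-mean} with $w=\max(\rho(\cdot,\widehat\cM)-\eta',0)$. For small $\delta$ and good $\sigma$ it provides $\varphi\in\widehat\cM^d$ with $\rho_2(\varphi,\psi)\le2\eta'$. If $\eta'$ is small enough, Lemma~\ref{L-mean} now shows that $\varphi\in\Map(\rho,F,\delta',\sigma)$ and $|A(\varphi)-x|\le\eta\sqrt d$.
\end{proof}

We smooth $S_\delta$ by means of the probability density
$$P_r(x)=\frac{\hg_r(\sigma_fx)}{\gamma_r(\Lambda_\sigma(f))}$$
on $\Tb^{nd}$. Its Fourier coefficients are
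\begin{equation}\label{E-kappa}
\kappa_r(u)=\frac{\gamma_r(\{w\in\Zb^{md}:w\sigma_f=u\})}{\gamma_r(\Lambda_\sigma(f))}\in[0,1].
\end{equation}
As they are nonnegative, the convolution $P_r*\hg_t$ attains its maximum at $0$. This maximum is
\begin{equation}\label{E-D}
D_f(t,r)=\sum_{u\in\Zb^{nd}}\gamma_t(u)\kappa_r(u).
\end{equation}

\begin{lemma}\label{L-Poisson}
The number $c=\log\detp f-\hgt(f)$ is finite and nonnegative. For each $t>0$, all limit points of $\gr D_f(t,r)$ as $r\to\infty$ lie between
$$k\log t-c\quad\text{and}\quad k\log t-c+m\log\theta(\|f\|_1/t).$$
\end{lemma}
\begin{proof}
Put $Q=t^{-2}\sigma_f\sigma_f^T+r^{-2}I$. By Poisson summation,
$$D_f(t,r)\,\gamma_r(\Lambda_\sigma(f))=\sum_{w\in\Zb^{md}}e^{-\pi wQw^T}=(\det Q)^{-1/2}\sum_{w\in\Zb^{md}}e^{-\pi wQ^{-1}w^T}.$$
The last sum lies between $1$ and $\theta\big((\|f\|_1^2t^{-2}+r^{-2})^{1/2}\big)^{md}$. The function $\lambda\mapsto\log(\lambda t^{-2}+r^{-2})$ is continuous on $[0,\infty)$, so weak convergence gives
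$$\gr(\det Q)^{-1/2}=(m-k)\log r-\frac12\int_{(0,\infty)}\log(\lambda t^{-2}+r^{-2})\,d\mu_f(\lambda).$$
Subtract $\gr\gamma_r(\Lambda_\sigma(f))$ and let $r\to\infty$. By Definition~\ref{D-height} and monotone convergence the limit is $k\log t-c$. This proves the bounds, with $c\in[-\infty,\infty)$.

Finally, Lemma~\ref{L-Gauss}(4) gives $D_f(t,r)\le\gamma_t(\Zb^{md}\sigma_f)\le\theta(t)^{\rank\sigma_f}$. Hence $k\log t-c\le k\log\theta(t)$. Letting $t\to\infty$ gives $c\ge0$.
\end{proof}

Next we determine the Laplace transform of the tube volumes. Put
$$I_\delta(t)=\int_{\Tb^{nd}}e^{-\pi t^2\dist(x,S_\delta)^2}dx,\qquad J(t)=\inf_{\delta>0}\gr I_\delta(t).$$

\begin{lemma}\label{L-Laplace}
We have $J(t)\le c-k\log t$ for all $t>0$, and $J(t)=c-k\log t+o(1)$ as $t\to\infty$.
\end{lemma}
\begin{proof}
Write $x=x_0+z$ with $x_0\in S_\delta$ and $|z|=\dist(x,S_\delta)$. Then
$$(P_r*\hg_t)(x)=\frac1{\gamma_r(\Lambda_\sigma(f))}\int_{\Tb^{nd}}\hg_t(y-z)\,\hg_r(\sigma_fy+\sigma_fx_0)\,dy.$$
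The substitution $y\mapsto-y$ shows that the integral is unchanged when $(z,x_0)$ is replaced by $(-z,-x_0)$. The function $\hg_t(y)\hg_r(y')$ is the periodization of a Gaussian on $\Rb^{nd}\times\Rb^{md}$. Averaging the two integrals and using \eqref{E-cosh}, we get
$$(P_r*\hg_t)(x)\ge e^{-\pi t^2\dist(x,S_\delta)^2-\pi r^2\delta^2d}\,D_f(t,r).$$
Integration over $x$ gives $I_\delta(t)\le e^{\pi r^2\delta^2d}/D_f(t,r)$. Let $\delta\to0$ and then $r\to\infty$. By Lemma~\ref{L-Poisson}, $J(t)\le c-k\log t$.

For the lower bound fix $\delta$ and let $r\ge\sqrt m/\delta$. By \eqref{E-tail}, the integral of $P_r$ outside $S_\delta$ is at most
$$2^{md}e^{-2r^2\delta^2d}\,\frac{\gamma_{r/2}(\Lambda_\sigma(f))}{\gamma_r(\Lambda_\sigma(f))}\le\frac12.$$
So $P'=P_r1_{S_\delta}$ has integral at least $1/2$. It is invariant under translation by the kernel of $\sigma_f$ in $\Rb^{nd}$. Let $V$ be the orthogonal complement of this kernel, so that $\dim V=\rank\sigma_f$. Integrating out the kernel, we have for every $\tau>0$
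$$(P'*\hg_\tau)(x)=\tau^{\dim V}\int_VP'(x-z)e^{-\pi\tau^2|z|^2}dz.$$
The integrand vanishes unless $|z|\ge\dist(x,S_\delta)$. With $T=(t^2+\tau^2)^{1/2}$ it follows that
$$(P'*\hg_T)(x)\le(T/\tau)^{\dim V}e^{-\pi t^2\dist(x,S_\delta)^2}(P'*\hg_\tau)(x).$$
The last factor is at most $D_f(\tau,r)$. Integration over $x$ gives
$$\tfrac12\le(T/\tau)^{\dim V}D_f(\tau,r)\,I_\delta(t).$$
Take growth rates and let $r\to\infty$. By \eqref{E-Luck} and Lemma~\ref{L-Poisson},
$$\gr I_\delta(t)\ge c-k\log T-m\log\theta(\|f\|_1/\tau).$$
This holds for every $\delta$. With $\tau=\sqrt t$ the right side is $c-k\log t+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-tube}]
We have already shown that $0\le\hgt(f)\le\log\detp f$. If $k=0$, then $f=0$, $c=0$ and $v'_\eps=0$ for all $\eps$, and Lemma~\ref{L-kernel} gives the result. So let $k>0$. Since $\Omega(k,\lambda\eps)=\Omega(k,\eps)+k\log\lambda$, Lemma~\ref{L-kernel} reduces the theorem to showing that $v'_\eps=\Omega(k,\eps)+c+o(1)$.

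Define $t$ by $\pi t^2\eps^2=k/2$. Then $\Omega(k,\eps)=k/2-k\log t$. Put
$$U(x)=\frac{\dist(x,S_\delta)^2}{\eps^2d},\qquad\text{so that}\qquad I_\delta(t)=\int e^{-kdU/2}.$$
We have $\vol\{U\le1\}\le e^{kd/2}I_\delta(t)$. Lemma~\ref{L-Laplace} therefore gives $v'_\eps\le\Omega(k,\eps)+c$.

For the lower bound fix $0<\eta<1$. Then
\begin{align*}
\int_{\{U\ge1+\eta\}}e^{-kdU/2}&\le e^{-kd\eta/2}\,I_\delta\big(t/\sqrt{1+\eta}\big),\\
\int_{\{U\le1-\eta\}}e^{-kdU/2}&\le e^{kd\eta/2}\,I_\delta\big(t/\sqrt{1-\eta}\big).
\end{align*}
Both $\log(1+\eta)-\eta$ and $\log(1-\eta)+\eta$ are negative. So by the upper bound in Lemma~\ref{L-Laplace} there is $\zeta>0$, depending only on $k$ and $\eta$, such that for each $\eps$ and all small $\delta$ both integrals have growth rate at most $c-k\log t-\zeta$. For small $\eps$ we also have $J(t)>c-k\log t-\zeta$. The integral over the remaining region $\{|U-1|<\eta\}$ then has growth rate at least $J(t)$. There the integrand is at most $e^{-kd(1-\eta)/2}$. Hence
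$$v'_{\eps\sqrt{1+\eta}}\ge J(t)+\frac{k(1-\eta)}2=\Omega(k,\eps)+c-\frac{k\eta}2+o(1).$$
Let $\eps\to0$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C-entropy}]
Write $h^\eps=h^\eps(\vartheta^A|\widehat\cM)$ and $v_\eps=v_\eps(\cM,A)$. Let $b_\eps$ be the growth rate of the volume of a ball of radius $\eps\sqrt d$ in $\Tb^{nd}$. Theorem~\ref{T-tube} for the $n\times n$ identity matrix says that $b_\eps=\Omega(n,\eps)+o(1)$.

We have $|A(\varphi)-A(\psi)|=\sqrt d\,\vartheta^A_2(\varphi,\psi)$. Packing and covering by balls give, for every $K\ge1$,
$$h^{2\eps}+b_\eps\le v_\eps,\qquad v_{K\eps}\le h^\eps+b_{(K+1)\eps}.$$
With $K=1$, Theorem~\ref{T-tube} yields $h^\eps=(n-k)|\log\eps|+O(1)$. If $k=n$, then letting $\eps\to0$ gives
$$c-n\log(1+1/K)\le h(\widehat\cM)\le c.$$
Let $K\to\infty$.
\end{proof}

\section{Mean volume and $L^2$-torsion}\label{S-torsion}

Part (1) of Theorem~\ref{T-torsion} follows from \eqref{E-full}.

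\begin{example}
Let $\Gamma$ be an infinite sofic group generated by $s_1,\dots,s_n$, and let $f=(1-s_1,\dots,1-s_n)$. Then $\widehat{\cM_f}$ is the group of divergence-free $\Tb$-valued flows on the Cayley graph. The operator $ff^*$ is the Laplacian, which is injective on $\ell^2(\Gamma)$. So the mean dimension is $n-1$, and the mean volume is half the logarithm of the determinant of the Laplacian. This is half the tree entropy of the Cayley graph \cite{Lyons}.
\end{example}

Part (2) rests on the following identity.

\begin{proposition}\label{P-exact}
Let $\Gamma$ be amenable. Suppose that $g\in M_{l,m}(\Zb\Gamma)$ and $f\in M_{m,n}(\Zb\Gamma)$ satisfy
$$(\Zb\Gamma)^{1\times l}g=\{u\in(\Zb\Gamma)^{1\times m}:uf=0\}.$$
Then $\hgt(f)+\hgt(g)=\log\detp g$.
\end{proposition}

We need two lemmas. The first says that a small number of linear conditions has little effect on a Gaussian sum.

\begin{lemma}\label{L-cut}
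Given $m\in\Nb$ and $t,C,\eta>0$, there is $\eta'>0$ with the following property. If $\Lambda$ is a subgroup of $\Zb^{md}$ and $\chi:\Zb^{md}\to\Zb^q$ is a homomorphism of operator norm at most $C$ with $q\le\eta'd$, then
$$\gamma_t(\Lambda)\le2e^{\eta d}\gamma_t(\Lambda\cap\ker\chi).$$
\end{lemma}
\begin{proof}
By Lemma~\ref{L-Gauss}(3), the vectors of norm at most $t\sqrt{md}$ carry at least half of $\gamma_t(\Lambda)$. By Lemma~\ref{L-sparse}(2), $\chi$ takes at most $e^{\eta d}$ values on them. Each fiber in $\Lambda$ is a coset of $\Lambda\cap\ker\chi$, so Lemma~\ref{L-Gauss}(1) completes the proof.
\end{proof}

The second is the quasitiling lemma \cite[Lemma 4.6]{KL13a}, in the form quoted in \cite[Section 5]{LL}.

\begin{lemma}\label{L-tiling}
Let $\Gamma$ be amenable, $K\subseteq\Gamma$ finite and $0<\eps<1/2$. There are nonempty finite sets $F_1,\dots,F_\ell\subseteq\Gamma$ with $|KF_i\setminus F_i|<\eps|F_i|$ which have the following property. For good $\sigma$, every $W\subseteq[d]$ with $|W|\ge(1-\eps)d$ contains sets $C_1,\dots,C_\ell$ such that $(s,v)\mapsto sv$ is injective on $\bigsqcup_iF_i\times C_i$ and its image has at least $(1-2\eps)d$ points.
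\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P-exact}]
We claim that for $0<t'<t$,
\begin{equation}\label{E-sandwich}
\begin{split}
\gr\gamma_{t'}(\Lambda_\sigma(f))&\le\liminf_{r\to\infty}\gr D_g(t,r)\\
&\le\limsup_{r\to\infty}\gr D_g(t,r)\le\gr\gamma_t(\Lambda_\sigma(f)).
\end{split}
\end{equation}
Granting this, take $t'=t-1$ and let $t\to\infty$. Definition~\ref{D-height} and Lemma~\ref{L-Poisson} give
$$(m-\rk f)\log t-\hgt(f)=\rk g\cdot\log t-\log\detp g+\hgt(g)+o(1).$$
Hence the coefficients of $\log t$ agree, and so do the constant terms. This is the proposition.

We start with the last inequality of \eqref{E-sandwich}. Put $\Lambda=\Zb^{ld}\sigma_g$. By \eqref{E-kappa} and \eqref{E-D}, $D_g(t,r)\le\gamma_t(\Lambda)$. Since $gf=0$, the matrix $\sigma_g\sigma_f$ has only $o(d)$ nonzero columns. Let $\chi(u)$ consist of the entries of $u\sigma_f$ in those columns. Then $\Lambda\cap\ker\chi\subseteq\Lambda_\sigma(f)$, and Lemma~\ref{L-cut} gives the inequality.

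For the first inequality let $\eta>0$. Let $K$ be a finite symmetric set containing the support of $f$. Apply Lemma~\ref{L-tiling} with a small $\eps$, and put $F_i'=\{s\in F_i:Ks\subseteq F_i\}$. Then $|F_i\setminus F_i'|\le\eps|K||F_i|$.

Let $H_i$ be the group of $u\in(\Zb\Gamma)^{1\times m}$ which are supported in $(F_i')^{-1}$ and satisfy $uf=0$. It is free abelian of finite rank. By exactness there is a homomorphism $u\mapsto u^\sharp$ from $H_i$ to $(\Zb\Gamma)^{1\times l}$ with $u^\sharp g=u$. Choose a finite set $E\subseteq\Gamma$ and a constant $C$ such that, for all $i$ and $u\in H_i$, the element $u^\sharp$ is supported in $E^{-1}$ and $|u^\sharp|\le C|u|$. Here $|u|$ is the $\ell^2$-norm of the coefficients.

Let $W$ be the set of $v\in[d]$ such that $\sigma_s^{-1}\sigma_{s'}v=\sigma_{s^{-1}s'}v$ for all $s$ in the supports of $f$ and $g$ and all $s'\in E\cup\bigcup_iF_i$. For good $\sigma$, Lemma~\ref{L-tiling} provides sets $C_i\subseteq W$. For a row vector $u=\sum_su_ss$ over $\Zb\Gamma$ and $v\in[d]$, put
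$$u[v]=\sum_s\delta_{sv}\,u_{s^{-1}}.$$
Let $v\in W$. By \eqref{E-row} we have $u[v]\sigma_f=(uf)[v]$ when $u$ is supported in $F_i^{-1}$, and $u^\sharp[v]\sigma_g=u[v]$ when $u\in H_i$.

Let $\Lambda'$ consist of the vectors in $\Lambda_\sigma(f)$ supported in $\bigcup_iF_i'C_i$. This union misses at most $(2+|K|)\eps d$ points. If $\eps$ was chosen small enough in terms of $m,t',\eta$ and $K$, then Lemma~\ref{L-cut} gives
\begin{equation}\label{E-interior}
\gamma_{t'}(\Lambda_\sigma(f))\le2e^{\eta d}\gamma_{t'}(\Lambda').
\end{equation}

Each $w\in\Lambda'$ has the form $\sum_i\sum_{v\in C_i}u_{i,v}[v]$, where $u_{i,v}$ is supported in $(F_i')^{-1}$ and $\sum|u_{i,v}|^2=|w|^2$. The product $u_{i,v}f$ is supported in $F_i^{-1}$. From $0=w\sigma_f=\sum(u_{i,v}f)[v]$ and the injectivity in Lemma~\ref{L-tiling}, we conclude that $u_{i,v}\in H_i$. Then $w^\sharp=\sum u_{i,v}^\sharp[v]$ satisfies $w^\sharp\sigma_g=w$. Splitting this sum according to $i$ and $s\in E$, we see that $|w^\sharp|\le C'|w|$ with $C'=\ell|E|C$.

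By Lemma~\ref{L-Gauss}(1), the coefficient \eqref{E-kappa} for the matrix $g$ satisfies $\kappa_r(w)\ge\gamma_r(w^\sharp)$. Hence $D_g(t,r)\ge\gamma_{t'}(\Lambda')$ as soon as $t^{-2}+(C'/r)^2\le(t')^{-2}$. Combine this with \eqref{E-interior} and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-torsion}(2)]
Proposition~\ref{P-exact} gives
$$\hgt(f_j)=\log\detp f_{j+1}-\hgt(f_{j+1})\qquad(1\le j<N).$$
Applied to $f=f_N$ and $g=0$, it gives $\hgt(f_N)=0$. Substitute these successively in $\mvol(\cM,A)=\log\detp f_1-\hgt(f_1)$.
\end{proof}

\section{Sofic algebraic entropy}\label{S-alg}

Here we define the algebraic entropy and prove Theorem~\ref{T-Peters}. Fix countable modules $\cM_1\subseteq\cM_2$. The letters $A,B,F$ denote nonempty finite subsets of $\cM_1,\cM_2,\Gamma$ respectively.

\begin{definition}\label{D-alg}
Let $R(B,F,\sigma)\subseteq\cM_2^d$ be the set of sums
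$$\sum_{v\in[d]}\sum_{s\in F}\big(\delta_vb_{v,s}-\delta_{sv}\,sb_{v,s}\big)\qquad\text{with }b_{v,s}\in B\cup\{0\}.$$
Let $S(A,B,F,\sigma)$ be the largest size of a set $E\subseteq A^d$ such that $x-x'\notin R(B,F,\sigma)$ for all distinct $x,x'\in E$. The \emph{algebraic entropy of $\cM_1$ relative to $\cM_2$} is
$$h^{\rm alg}(\cM_1|\cM_2)=\sup_A\inf_{B,F}\gr S(A,B,F,\sigma).$$
\end{definition}

\begin{remark}
If $\cM_2$ is a torsion group, we may take $A$ and $B$ to be finite subgroups. Then $R(B,F,\sigma)$ is a subgroup, and $S(A,B,F,\sigma)$ is the order of the image of $A^d$ in the quotient by it. So in this case $h^{\rm alg}$ is the relative mean length of \cite{LL} for the length function given by the logarithm of the order.
\end{remark}

Given $A,B,F,\sigma$, put $p=|A|d$ and $q=|B||F|d$. Let $\alpha:\Zb^p\to\cM_2^d$ send the basis vectors to the elements $\delta_va$ with $a\in A$. Let $\beta:\Zb^q\to\cM_2^d$ send them to the elements $\delta_vb-\delta_{sv}sb$ with $b\in B$ and $s\in F$. Put
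$$L=\{(u,w)\in\Zb^p\times\Zb^q:\alpha(u)+\beta(w)=0\}.$$
Since characters extend from subgroups, the annihilator $L^\perp\subseteq\Tb^p\times\Tb^q$ consists of the pairs $(\varphi\circ\alpha,\varphi\circ\beta)$ with $\varphi\in\widehat{\cM_2}^{\,d}$. For $a,b>0$ we define two packing numbers.
\begin{itemize}
\item $N(a,b)$ is the largest number of points $(x_i,y_i)\in L^\perp$ with $|y_i|\le b$ and $|x_i-x_j|>a$ for $i\ne j$.
\item $N^*(a,b)$ is the largest number of points $u_i\in\Zb^p$ with $|u_i|\le a$ such that, for $i\ne j$, no $w$ with $|w|\le b$ satisfies $(u_i-u_j,w)\in L$.
\end{itemize}
Set
\begin{align*}
T(A,\eps)&=\inf_{B,F}\inf_{\delta>0}\gr N(\eps\sqrt d,\delta\sqrt d),\\
T^*(A,\lambda)&=\inf_{B,F}\inf_{\xi>0}\gr N^*(\lambda\sqrt d,\xi\sqrt d).
\end{align*}

\begin{lemma}\label{L-translate}
We have
$$h(\widehat{\cM_1}|\widehat{\cM_2})=\sup_{A,\eps}T(A,\eps),\qquad h^{\rm alg}(\cM_1|\cM_2)=\sup_{A,\lambda}T^*(A,\lambda).$$
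\end{lemma}
\begin{proof}
For $\varphi,\psi\in\widehat{\cM_2}^{\,d}$ we have
$$|(\varphi-\psi)\circ\alpha|^2=d\,\vartheta^A_2(\varphi,\psi)^2,\qquad|\varphi\circ\beta|^2=d\sum_{s\in F}\vartheta^{sB}_2(s\varphi,\varphi\circ\sigma_s)^2.$$
Let $\rho$ be a compatible metric on the dual of either module. By Lemma~\ref{L-mean}, each $\vartheta^E_2$ with $E$ finite is uniformly small when $\rho_2$ is small. Conversely, given $\eps>0$, compactness provides a finite $E$ such that $\rho\le\eps$ wherever $\vartheta^E=0$. Then Lemma~\ref{L-mean} shows that $\rho_2\le2\eps$ when $\vartheta^E_2$ is small. Hence the conditions $|\varphi\circ\beta|\le\delta\sqrt d$ and $\varphi\in\Map(\rho,F,\delta,\sigma)$ are mutually cofinal, and the pseudometrics $\vartheta^A$ can replace a metric on $\widehat{\cM_1}$. This gives the first formula.

For a finite set $E$ in a module, let $E^{(K)}$ be the set of integer combinations of its elements with coefficients in $[-K,K]$. The \emph{large part} of an integer vector is obtained by replacing its entries in $[-K,K]$ by $0$.

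Fix $A,B,F,\xi$ and $\eta>0$. By Lemma~\ref{L-sparse}(1) there is $K$ such that the vectors $w\in\Zb^q$ with $|w|\le\xi\sqrt d$ have at most $e^{\eta d}$ large parts. Let $E\subseteq A^d$ realize $S(A,B^{(2K)},F,\sigma)$. Call $x,x'\in E$ related if $x'-x=\beta(w)$ for some $w$ with $|w|\le\xi\sqrt d$. If $x'$ and $x''$ are related to $x$ through vectors with the same large part, then $x'-x''\in R(B^{(2K)},F,\sigma)$, so $x'=x''$. Thus each point is related to at most $e^{\eta d}$ points, itself included, and $E$ contains at least $e^{-\eta d}|E|$ pairwise unrelated points. Each point of $A^d$ is $\alpha(u)$ for some $u$ with $|u|=\sqrt d$. Therefore
$$S(A,B^{(2K)},F,\sigma)\le e^{\eta d}N^*(\sqrt d,\xi\sqrt d),$$
and $h^{\rm alg}(\cM_1|\cM_2)\le\sup_AT^*(A,1)$.

Conversely, fix $A,\lambda$ and $\eta>0$. Choose $K$ such that the vectors $u\in\Zb^p$ with $|u|\le\lambda\sqrt d$ have at most $e^{\eta d}$ large parts. For any $B,F$, take points $u_i$ realizing $N^*(\lambda\sqrt d,\sqrt{|F|d})$. A proportion at least $e^{-\eta d}$ of them have a common large part $u$. For these, $\alpha(u_i-u)\in(A^{(K)})^d$. Every element of $R(B,F,\sigma)$, including $0$, is $\beta(w)$ for some $w$ with $|w|\le\sqrt{|F|d}$. So $\alpha(u_i-u_j)\notin R(B,F,\sigma)$ for $i\ne j$. Therefore
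$$N^*(\lambda\sqrt d,\sqrt{|F|d})\le e^{\eta d}S(A^{(K)},B,F,\sigma),$$
and $T^*(A,\lambda)\le\eta+h^{\rm alg}(\cM_1|\cM_2)$.
\end{proof}

We compare both packing numbers with one ratio of theta series. Let $t,r>0$ and $L_0=\{w:(0,w)\in L\}$. Let $P$ be the probability measure on $L^\perp$ with density $\hg_r(y)/\gamma_r(L_0)$ with respect to normalized Haar measure. Let $\mu=\gamma_t/\theta(t)^p$, a probability measure on $\Zb^p$ with Fourier transform $\widehat\mu=\hg_t/\hg_t(0)\in(0,1]$. The even function
$$\kappa(u)=\int e^{2\pi i\langle u,x\rangle}dP(x,y)=\frac{\gamma_r(\{w:(u,w)\in L\})}{\gamma_r(L_0)}$$
takes values in $[0,1]$. Define $Z=Z(t,r)$ by
$$\frac1Z=\int\widehat\mu(x)\,dP(x,y)=\sum_{u\in\Zb^p}\mu(u)\kappa(u).$$

\begin{lemma}\label{L-four}
Let $a,b,t,r>0$.
\begin{enumerate}
\item If $rb\ge\sqrt q$, then $Z\le4e^{4\pi t^2a^2}N(a,b)$.
\item If $t^2a^2\ge2p\log(2\lceil\sqrt p/a\rceil)$, then $N(a,b)\le2e^{\pi r^2b^2}Z$.
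\item If $a\ge t\sqrt p$, then $Z\le4e^{4\pi b^2/r^2}N^*(a,b)$.
\item If $b^2\ge2r^2(\pi a^2+p+q)$, then $N^*(a,b)\le2e^{\pi a^2/t^2}Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $N=N(a,b)$ and $N^*=N^*(a,b)$, realized by points $(x_i,y_i)$ and $u_i$.

(1). By \eqref{E-tail}, $P(|y|>b)\le2^qe^{-2r^2b^2}\le1/2$. By maximality, the set $\{|y|\le b\}$ splits into $N$ Borel pieces on each of which $x$ stays within $a$ of some $x_i$. By the Cauchy-Schwarz inequality, two independent samples from $P$ lie in the same piece with probability at least $1/(4N)$. In that case \eqref{E-shift} gives $\widehat\mu(x-x')\ge e^{-4\pi t^2a^2}$. Hence
$$\frac{e^{-4\pi t^2a^2}}{4N}\le\iint\widehat\mu(x-x')\,dP\,dP=\sum_u\mu(u)\kappa(u)^2\le\frac1Z.$$

(2). Dividing $\Tb^p$ into cubes of diameter at most $a$ shows that $N\le\lceil\sqrt p/a\rceil^p$. Any $x$ is within $a/2$ of at most one $x_i$. For the other indices, \eqref{E-tail} gives $\widehat\mu(x-x_i)\le2^pe^{-t^2a^2/2}\le1/N$. So $\sum_i\widehat\mu(x-x_i)\le2$. Haar measure on $L^\perp$ is invariant under translation by $(x_i,y_i)$ and under negation. With \eqref{E-shift} this gives
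$$\int\widehat\mu(x-x_i)\,dP=\int_{L^\perp}\widehat\mu(x)\,\frac{\hg_r(y+y_i)+\hg_r(y-y_i)}{2\gamma_r(L_0)}\ge\frac{e^{-\pi r^2b^2}}Z.$$
Sum over $i$.

(3). By Lemma~\ref{L-Gauss}(3), $\mu(|u|\le a)\ge1/2$. By maximality, this ball splits into $N^*$ pieces such that, for $u,u'$ in the same piece, $(u-u',w)\in L$ for some $w$ with $|w|\le2b$. In that case Lemma~\ref{L-Gauss}(1) gives $\kappa(u-u')\ge e^{-4\pi b^2/r^2}$. As in (1),
$$\frac{e^{-4\pi b^2/r^2}}{4N^*}\le\sum_{u,u'}\mu(u)\mu(u')\kappa(u-u')=\int\widehat\mu^{\,2}\,dP\le\frac1Z.$$

(4). We have $N^*\le e^{\pi a^2}\theta(1)^p\le e^{\pi a^2+p}$. For any $u$, at most one index $i$ admits a $w$ with $|w|\le b/2$ and $(u-u_i,w)\in L$. For the other indices, Lemma~\ref{L-Gauss}(3) gives $\kappa(u-u_i)\le2^qe^{-b^2/(2r^2)}\le1/N^*$. So $\sum_i\kappa(u-u_i)\le2$. By \eqref{E-cosh},
$$\sum_u\mu(u)\kappa(u-u_i)=\sum_u\frac{\mu(u+u_i)+\mu(u-u_i)}2\,\kappa(u)\ge\frac{e^{-\pi a^2/t^2}}Z.$$
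Sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-Peters}]
Fix $A$. By Lemma~\ref{L-translate} it suffices to show that $\sup_\eps T(A,\eps)=\sup_\lambda T^*(A,\lambda)$.

Given $\eps$, choose $t$ with $t^2\eps^2\ge2|A|\log(2\lceil\sqrt{|A|}/\eps\rceil)$ and put $\lambda=t\sqrt{|A|}$. For all $B,F$ and $\xi,r,\delta>0$, parts (2) and (3) of Lemma~\ref{L-four} give
$$N(\eps\sqrt d,\delta\sqrt d)\le8\,e^{(\pi r^2\delta^2+4\pi\xi^2/r^2)d}\,N^*(\lambda\sqrt d,\xi\sqrt d).$$
Take growth rates, let $\delta\to0$, and then let $r\to\infty$. Since $\lambda$ does not depend on $B,F,\xi$, we get $T(A,\eps)\le T^*(A,\lambda)$.

Conversely, given $\lambda$ and $\eps$, put $t^2=\lambda/(2\eps)$. For any $B,F,\delta$ take $r=\sqrt{|B||F|}/\delta$ and $\xi^2=2r^2(\pi\lambda^2+|A|+|B||F|)$. Parts (4) and (1) give
$$N^*(\lambda\sqrt d,\xi\sqrt d)\le8\,e^{4\pi\lambda\eps d}\,N(\eps\sqrt d,\delta\sqrt d).$$
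Thus $T^*(A,\lambda)\le T(A,\eps)+4\pi\lambda\eps$. Let $\eps\to0$.
\end{proof}

\section{The addition formula}\label{S-addition}

We now prove Theorem~\ref{T-addition}. The inequality ``$\ge$'' adapts the argument for metric mean dimension in \cite[Section 10]{LL}. For the reverse inequality, the point is to choose the scale in the base only after the accuracy in the fiber has been fixed.

\begin{proof}[Proof of Theorem~\ref{T-addition}]
Choose a $G$-invariant compatible metric $\rho$ on $X$ and a bi-invariant compatible metric $\tau$ on $G$. Put
$$\rho^K(x,y)=\min_{k\in K}\rho(x,yk),\qquad\tau^K(g,g')=\min_{k\in K}\tau(g,g'k),$$
and define $\rho^G$ in the same way. These are pullbacks of compatible metrics on $X/K$, $G/K$ and $X/G$. Since $h(X)\ne-\infty$ and $G$ has a $\Gamma$-fixed point, all growth rates below are finite and nonnegative. Fix $\eps>0$.

We begin with ``$\ge$''. Because $G$ acts freely, $\rho^K(xg,xg')=0$ implies $\tau^K(g,g')=0$. So Lemma~\ref{L-mean} gives $0<\eps'\le\eps$ such that, for $\varphi\in X^d$ and $g,g'\in G^d$,
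$$\tau^K_2(g,g')>\eps\quad\text{implies}\quad\rho^K_2(\varphi g,\varphi g')>\eps'.$$
Given $F$ and $\delta$, the same lemma gives $\delta'>0$ with
$$\Map(\rho,F,\delta',\sigma)\cdot\Map(\tau,F,\delta',\sigma)\subseteq\Map(\rho,F,\delta,\sigma).$$
Take a $(\rho^G_2,\eps)$-separated set $\Phi\subseteq\Map(\rho,F,\delta',\sigma)$ and a $(\tau^K_2,\eps)$-separated set $\Psi\subseteq\Map(\tau,F,\delta',\sigma)$. Since $\rho^K_2(\varphi g,\varphi'g')\ge\rho^G_2(\varphi,\varphi')$, the $|\Phi||\Psi|$ products $\varphi g$ are $(\rho^K_2,\eps')$-separated. Hence
$$h^{\eps'}(\rho^K|X)\ge h^\eps(\rho^G|X)+h^\eps(\tau^K|G).$$
Letting $\eps\to0$ proves ``$\ge$''.

For ``$\le$'', use Lemma~\ref{L-mean} to choose a new $\eps'>0$ such that
$$\tau^K_2(g,g')\le2\eps'\quad\text{implies}\quad\rho^K_2(\varphi g,\varphi g')\le\eps/2.$$
Fix $F$ and $\delta$. We claim that there is $0<\eta\le\eps/4$ with the following property: if $\varphi,\varphi'\in\Map(\rho,F,\eta,\sigma)$ and $g\in G^d$ satisfy $\rho_2(\varphi',\varphi g)\le\eta$, then $g\in\Map(\tau,F,\delta,\sigma)$.

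To see this, let $s\in F$ and consider on $X^4\times G^2$ the functions
$$u=\rho(sx,y)+\rho(sx',y')+\rho(x',xg_1)+\rho(y',yg_2),\qquad w=\tau(sg_1,g_2).$$
If $u=0$, then $yg_2=y'=s(xg_1)=y(sg_1)$, so $w=0$ by freeness. Evaluate $u$ at
$$(x,y,x',y',g_1,g_2)=(\varphi_v,\varphi_{sv},\varphi'_v,\varphi'_{sv},g_v,g_{sv}).$$
As $\sigma_s$ is a permutation, the root mean square of these values over $v$ is at most $4\eta$. The claim follows from Lemma~\ref{L-mean}.

Now let $F'\supseteq F$ and $\delta'\le\eta$. Take a maximal $(\rho^G_2,\eta)$-separated set $\Phi\subseteq\Map(\rho,F',\delta',\sigma)$ and a maximal $(\tau^K_2,\eps')$-separated set $\Psi\subseteq\Map(\tau,F,\delta,\sigma)$. For each $\varphi'\in\Map(\rho,F',\delta',\sigma)$ there are $\varphi\in\Phi$ and $g\in G^d$ with $\rho_2(\varphi',\varphi g)\le\eta$. By the claim, there is $\psi\in\Psi$ with $\tau^K_2(g,\psi)\le\eps'$. Two maps $\varphi'$ which lead to the same pair $(\varphi,\psi)$ are at $\rho^K_2$-distance at most $2\eta+\eps/2\le\eps$. Hence
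$$N_\eps(\Map(\rho,F',\delta',\sigma),\rho^K_2)\le|\Phi||\Psi|.$$
Take growth rates and the infimum over $F',\delta'$. Since $h^\eta(\rho^G|X)\le h(X/G|X)$, we obtain
$$h^\eps(\rho^K|X)\le h(X/G|X)+\gr N_{\eps'}(\Map(\tau,F,\delta,\sigma),\tau^K_2).$$
The right side no longer involves $\eta$. Take the infimum over $F,\delta$, and let $\eps\to0$.
\end{proof}

Combining Theorems~\ref{T-Peters} and \ref{T-addition}, we find that algebraic entropy satisfies the same addition formula as the sofic mean length \cite[Theorem 1.1]{LL}, with no local finiteness assumption.

\begin{corollary}
For countable $\Zb\Gamma$-modules $\cM_1\subseteq\cM_2\subseteq\cM_3$,
$$h^{\rm alg}(\cM_2|\cM_3)=h^{\rm alg}(\cM_1|\cM_3)+h^{\rm alg}(\cM_2/\cM_1|\cM_3/\cM_1).$$
\end{corollary}
\begin{proof}
Take $X=\widehat{\cM_3}$, let $G=\widehat{\cM_3/\cM_1}$ act by translation, and put $K=\widehat{\cM_3/\cM_2}$. Then $X/K=\widehat{\cM_2}$, $X/G=\widehat{\cM_1}$ and $G/K=\widehat{\cM_2/\cM_1}$.
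\end{proof}

\end{document}
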